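# A power saving in the concentration of the free energy of lattice directed polymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the directed polymer on $\mathbb Z^d$ in an i.i.d. environment, Liu and Watbled proved that the free energy deviates from its mean by $x\le1$ with probability at most $2e^{-cnx^2}$. Under the same moment assumption, we replace $x^2$ by $x^{1/(1-\chi)}$, where $\chi<1/2$ depends only on $d$. In particular, the random and nonrandom fluctuations of $\log Z_n$ are both $O(n^\chi)$, in every dimension and at every positive temperature. Nothing is assumed about the limit shape.

## 1. Introduction

Let $(S_k)$ be simple random walk on $\mathbb Z^d$, let $(\eta(k,y))$ be i.i.d., and fix $\beta>0$. Put
$$Z_n(y)=E_S\Big[e^{\beta\sum_{k=1}^n\eta(k,S_k)};\,S_n=y\Big],\qquad Z_n=\sum_yZ_n(y),\qquad f=\lim_n\frac1n\mathbb E\log Z_n .$$
Our only assumption is that of Liu and Watbled [9]:
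$$\mathbb E\,e^{\beta|\eta(0,0)|}<\infty. \tag{1}$$

### Previous results

Liu and Watbled [9, Theorem 1.4] deduced from their martingale inequality that
$$\mathbb P\big(|\log Z_n-\mathbb E\log Z_n|>nx\big)\le 2e^{-cnx^2},\qquad 0<x\le1. \tag{2}$$
They also showed that $n^{-1}\log Z_n\to f$ at rate $\sqrt{\log n/n}$. For general martingales the exponent $2$ cannot be improved, by the central limit theorem.

Alexander and Zygouras [2] gained a logarithm for "nearly gamma" environments with $\mathbb Ee^{4\beta|\eta|}<\infty$. They proved exponential concentration at scale $\sqrt{n/\log n}$, and the bound $nf-\mathbb E\log Z_n=O(\sqrt{n/\log n}\,\log\log n)$. To my knowledge these are the best general bounds for this model. Much better ones are known in special cases, such as weak disorder and exactly solvable models [10].

Power savings were recently obtained for rotationally invariant first-passage percolation, by Basu, Sidoravicius and Sly [4] in the plane and by Armstrong and Bou-Rabee [3] in all dimensions. Both proofs use that the limit shape is a ball. The lattice version announced in [3] assumes a nondegenerate $C^{2,\alpha}$ condition on the time constant, which is not known for any weight distribution.

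### The new result

For $|\xi|_1<1$, let $y_n$ be sites reachable at time $n$ with $|y_n-n\xi|$ bounded, and let $f(\xi)=\lim n^{-1}\mathbb E\log Z_n(y_n)$.

**Theorem.** *For every $d\ge1$ there is $\chi=\chi(d)\in(0,1/2)$ with the following property. Assume (1), and let $X_n$ be either $\log Z_n-nf$ or $\log Z_n(y_n)-nf(\xi)$. Then there are $c_1,C_1>0$ such that for all $n\ge1$,*
$$\mathbb E\,e^{\theta X_n}\le C_1\exp\big(C_1n|\theta|^{1/\chi}\big),\qquad |\theta|\le c_1, \tag{3}$$
$$\mathbb P(|X_n|>nx)\le 2\exp\big(-c_1nx^{1/(1-\chi)}\big),\qquad 0<x\le1. \tag{4}$$
*The same bounds hold for $X_n-\mathbb EX_n$. In particular $\|X_n\|_q=O(n^\chi)$ for every $q<\infty$, and*
$$\operatorname{Var}\log Z_n=O(n^{2\chi}),\qquad 0\le nf-\mathbb E\log Z_n=O(n^\chi),$$
$$n^{-1}\log Z_n-f=O\big((\log n/n)^{1-\chi}\big)\quad\text{a.s.}$$

Since $1/(1-\chi)<2$, this improves (2), the rates in [9] and the bounds of [2] by a power. The gap $1/2-\chi$ given by the proof is very small. Some restriction on $\xi$ is necessary, since for $\xi=e_1$ there is only one path.

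### Method and credit

We assume a tail bound with constant $A$ at all scales, and prove it with $A/2$. Amplifying a gain at one scale into a power is also the strategy of [3, 4]. We use averaging over translates, due to Benjamini, Kalai and Schramm [5], a halving argument in the style of Burago [6], and a convex hull argument in the style of Alexander [1].

Three ingredients replace curvature.

1. The tail bound is weighted by the volume of a convex body of cheap displacements. The weight pays for union bounds in directions where the shape function is singular (Section 4).
2. Inserting fresh layers of environment shows that the free energy is almost invariant under translating one time slab (Section 5, Step 3).
3. This invariance forces the Efron–Stein sum over time slabs to halve, up to a small error, when the slabs are merged into longer ones (Section 5, Step 4).

## 2. Preliminaries

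Put $D=d+1$ and $\omega=\beta\eta$, extended to an i.i.d. field on $\mathbb Z^D$. Write points of $\mathbb R^D$ as $u=(t(u),\bar u)$, and identify $z\in\mathbb R^d$ with $(0,z)$. Let $\Lambda$ be the set of integer points with even coordinate sum. Let $\mathcal C=\{|\bar u|_1\le t(u)\}$, so that $\Lambda_+=\Lambda\cap\mathcal C$ is the set of reachable points. Let $[u]$ be a nearest point of $\Lambda$ with time $\lfloor t(u)\rfloor$. A *layer* is the environment at one time, and a *slab* is an integer time interval $(t_0,t_1]$.

For $y-x\in\Lambda_+$, let $Z(x,y)$ be the partition function of walks from $x$ to $y$. It depends on the layers in $(t(x),t(y)]$. Fix a linear form $\ell$ with $\mathbb E\log Z(0,u)\le\ell(u)$ on $\Lambda_+$. By superadditivity, $\ell(u)=f\,t(u)$ is one choice. Set
$$T(x,y)=\ell(y-x)-\log Z(x,y),\qquad \tau(u)=\mathbb ET(0,u)\ge0.$$
Both $T$ and $\tau$ are subadditive. Define
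$$\varphi(u)=\inf\Big\{\sum\gamma_i\tau(u_i):\ \gamma_i\ge0,\ u_i\in\Lambda_+,\ \sum\gamma_iu_i=u\Big\}.$$
This function is convex and positively homogeneous. It satisfies $0\le\varphi\le O(t)$ on $\mathcal C$ and is $+\infty$ elsewhere. For $u\in\Lambda_+$ rational coefficients suffice, so $\varphi(u)=\lim_k\tau(ku)/k\le\tau(u)$. Put
$$G(x,y)=T(x,y)-\varphi(y-x),\qquad G(u)=G(0,u),\qquad a(u)=\mathbb EG(u)\ge0.$$

A *skeleton* is a sequence $0=x_0,\dots,x_k=u$ with increments in $\Lambda_+\setminus\{0\}$. Its *pieces* are the pairs $(x_{i-1},x_i)$. The paths through it contribute $\exp(-\sum T(x_{i-1},x_i))$ to $e^{-T(0,u)}$.

**Constants.** The letters $C,c$ denote positive constants depending **only on $d$**. Constants in $O(\cdot)$ may also depend on the law of $\omega$, on $\ell$, and on the parameter $h$ below. They never depend on the parameters $A,N$ below.

### Diffusive bounds

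Let $F$ be the logarithm of any partition function over $n$ layers, with deterministic nonnegative path weights. Then
$$\mathbb E e^{\theta(F-\mathbb EF)}\le e^{O(n\theta^2)},\qquad|\theta|\le1/2. \tag{5}$$
We recall the proof from [9]. Removing the weights of layer $j$ changes $F$ by $Y=\log\sum_y\alpha_ye^{\omega(j,y)}$, where the probability vector $\alpha$ is independent of that layer. By Jensen's inequality, $\mathbb E[e^{\pm Y}\mid\text{other layers}]\le\mathbb Ee^{|\omega|}$. Hence the martingale differences $V_j$ of $F$ satisfy $\mathbb E[e^{|V_j|}\mid\mathcal F_{j-1}]\le K_0:=4(\mathbb Ee^{|\omega|})^2$. Under this condition, [9, Theorem 2.1] bounds the left side of (5) by $\exp(nK_0\theta^2/(1-|\theta|))$.

Let $\Gamma_n$ be the maximum of $|T(x,y)-\tau(y-x)|$ over $x,y-x\in\Lambda_+$ with $t(y)\le n$. By (5),
$$\mathbb P(\Gamma_n>s)=O\big(n^{2D}e^{-s/(2\sqrt n)}\big),\qquad\mathbb E\Gamma_n=O(\sqrt n\log 2n). \tag{6}$$

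**Lemma 1.** *There is $\delta>0$ such that $\varphi(u)<\delta t(u)$ implies $|\bar u|_1\le(1-2\delta)t(u)$.*

*Proof.* Let $u\in\Lambda_+$ have time $n$ and $|\bar u|_1\ge(1-2\delta)n$, and put $k=\lfloor\delta n\rfloor$. Choose $e=\pm e_1$ with $e\cdot\bar u\le0$. A path to $u$ has at most $k$ steps equal to $e$.

Let $u^+=u+k(1,e)$. For a $k$-element set $Q\subset\{1,\dots,n+k\}$, let $Z_Q$ be the contribution to $Z(0,u^+)$ of the paths whose steps at times in $Q$ all equal $e$. Such a path has at most $2k$ steps $e$, so $Z(0,u^+)\ge4^{-k}\sum_QZ_Q$.

The layers outside $Q$, suitably translated, form an i.i.d. environment. Jensen's inequality in the layers of $Q$ therefore gives $\mathbb E\log Z_Q\ge\mathbb E\log Z(0,u)-O(k)$. By concavity of the logarithm,
$$0\le\tau(u^+)\le\tau(u)+O(k)-\log\tbinom{n+k}k\le\tau(u)-k\big(\log(1/\delta)-O(1)\big).$$
For small $\delta$ this gives $\tau(u)\ge k$. Applying this to multiples of $u$ gives $\varphi(u)\ge\delta n$.

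This proves the lemma for rational directions. If the convex set $\{\xi:\varphi(1,\xi)<\delta\}$ contained a point with $|\xi|_1>1-2\delta$, it would contain an open set of such points, because $\varphi(1,\cdot)$ is bounded on the $\ell^1$ ball. ∎

Call $u$ *central* if $\varphi(u)<\delta t(u)$. By Lemma 1 and convexity, for central $u$,
$$\varphi(u+w)=\varphi(u)+O(|w|)\quad\text{when }|w|/t(u)\text{ is small enough}. \tag{7}$$
Every interior point $u$ of $\mathcal C$ has a *supporting form*, that is, a linear $g\le\varphi$ with $g(u)=\varphi(u)$. For central $u$ its coefficients are $O(1)$.

**Lemma 2.** *For central $u\in\Lambda_+$ with time $n$, and fixed $q$, we have $\|G(u)\|_q=O(\sqrt n\log2n)$.*

*Proof.* By (5) it suffices to bound $a(u)$. The Hobby–Rice theorem [8] says that an absolutely continuous curve in $\mathbb R^D$ can be cut at $D$ points or fewer so that the increments of the odd parts and of the even parts have equal sums.

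Let $w=(2k_0,0)$, with $k_0$ a large constant, and let $v\in\Lambda_+\setminus\{0\}$ have time $t$. Apply the theorem to a path from $0$ to $2v+w$, and round the cut times. We obtain a skeleton with at most $D+1$ pieces, divided into two groups. Each group has total increment within $C$ of $v+w/2$. Adding a bounded vector of $\Lambda_+$ to it gives $v+w$. So the values of $\tau$ on the pieces sum to at least $2\tau(v+w)-O(1)$.

There are $O(t^C)$ such skeletons, so (6) gives
$$2\tau(v+w)\le\tau(2v+w)+O(\sqrt t\log2t).$$
Iterating with $2v,4v,\dots$ gives $\tau(v+w)\le\varphi(v)+O(\sqrt t\log2t)$. For large $n$, take $v=u-w$ and use (7). ∎

### Cheap displacements

Write $v\prec_\Delta u$ if $\varphi(v)+\varphi(u-v)\le\varphi(u)+\Delta$. Define
$$W(u,\lambda)=\{z\in\mathbb R^d:\varphi(u+z)+\varphi(u-z)\le2\varphi(u)+\lambda\},\qquad M(u,\lambda)=1+\operatorname{vol}W(u,\lambda).$$
The set $W(u,\lambda)$ is convex, symmetric, and contained in $\{|z|_1\le t(u)\}$. The following facts come directly from the sublinearity and nonnegativity of $\varphi$.

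* **(W1)** $W(bu,b\lambda)=bW(u,\lambda)$, and $W(bu,\lambda)$ increases with $b$ and with $\lambda$.
* **(W2)** If $v\prec_\Delta u$, then $\varphi(v)\le\varphi(u)+\Delta$, $\;W(v,\lambda)\subset W(u,\lambda+2\Delta)$, and $v-\frac{t(v)}{t(u)}u\in W(u,\Delta)$.
* **(W3)** If $v\prec_\Delta v'\prec_{\Delta'}u$, then $v\prec_{\Delta+\Delta'}u$. If $v\prec_\Delta bu$ and $v'\prec_{\Delta'}b'u$, then $v+v'\prec_{\Delta+\Delta'}(b+b')u$.
* **(W4)** If $z\in W(u,\lambda)$, then $u+z\prec_\lambda2u$, and $\varphi(u+z)\le g(u+z)+\lambda$ for every supporting form $g$ at $u$.

For the last part of (W2), write $v=bu+z$. Then $u+z=v+(1-b)u$ and $u-z=(u-v)+bu$.

## 3. The bootstrap

Let $h$ be a large integer depending only on $d$, and set
$$H=2^h,\qquad p=20h^2,\qquad K=2^p.$$
We repeatedly use two facts: $K^{C/p}=2^C$ does not depend on $h$, and $H$ exceeds any fixed power of $p$ when $h$ is large.

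For $A,N,\lambda\ge1$ and $t=t(u)$, define
$$\rho(u,\lambda)=A\Big(\frac{\sqrt t}\lambda\Big)^p\,\frac{(\varphi(u)+\lambda)^{100D}}{(t\wedge N)^{80D}}\,M(u,\lambda)^2 .$$
Let $\mathcal H(A)$ be the statement
$$\mathbb P(|G(u)|>\lambda)\le\rho(u,\lambda)\quad\text{for all central }u\in\Lambda_+\text{ and all }\lambda\ge1.$$

**Proposition 3.** *There is $A_0$, independent of $N$, such that $\mathcal H(A_0)$ holds.*

Lemma 2 gives
$$\mathbb P(|G(u)|>\lambda)=O\big((\sqrt t/\lambda)^p\log^p2t\big). \tag{8}$$
Considering $\lambda\ge\sqrt t$ and $\lambda<\sqrt t$ separately, we see that $\mathcal H(A)$ holds for some finite $A$ depending on $N$. It therefore suffices to show that $\mathcal H(A)$ implies $\mathcal H(A/2)$ whenever $A\ge A_0$. **We assume $\mathcal H(A)$ until the end of Section 6.**

Call a pair $(u,\lambda)$, with $u\in\mathcal C$, $\lambda\ge1$ and $n=t(u)$, *admissible* if
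$$\rho(u,\lambda)\le2,\qquad\varphi(u)+\lambda=O(n^{0.9}),\qquad n\text{ is large}.$$
The implied constant is arbitrary but fixed, and the threshold for $n$ may depend on it, though not on $A$ or $N$. Both are adjusted only finitely many times.

For an admissible pair, put
$$\sigma=\lambda\rho(u,\lambda)^{1/p},\qquad\sigma_t=\sigma\sqrt{t/n},\qquad\lambda_t=\lambda\sqrt{t/n},\qquad\Psi_t(s)=\Big(\frac{C\sigma_t}s\Big)^p\Big(1+\frac s\lambda\Big)^C.$$
The constant in $\Psi$ may change from line to line. Thus $\Psi$ absorbs factors $K^C(1+s/\lambda)^C$. Note that $n^{1/3}\le\sigma\le2\lambda$, so errors of size $O(\log n)$ are negligible compared with $\sigma/K^C$. For $t\le K^2n$, integration shows that a variable with tail at most $\Psi_t$ has $L^{p/2}$ norm at most $C\sigma_t$.

**Lemma 4.** *Let $(u,\lambda)$ be admissible. If $s\ge1$, $t=t(v)\ge n/K^2$ and $v\prec_{K^2(\lambda+s)}K^2u$, then*
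$$\rho(v,s)\le\Psi_t(s)\min\{1,\,M(v,s)/M(u,\lambda)\}^2.$$

*Proof.* We have $t\wedge N\ge(n\wedge N)/K^2$. By (W1) and (W2),
$$\varphi(v)+s\le2K^2(1+s/\lambda)(\varphi(u)+\lambda),\qquad M(v,s)\le\big(3K^2(1+s/\lambda)\big)^dM(u,\lambda).$$
Substitute these in the definition of $\rho$. ∎

Call $v$ *tame* if $t=t(v)\ge n/K^2$ and $v\prec_{K^2\lambda}K^2u$. By (7), if these conditions hold with $K$ in place of $K^2$, then every vector $v+O(1)$ is tame. Tame vectors are central. Lemma 4 shows that for tame $v$ the pair $(v,C\lambda_t)$ is admissible, for a suitable $C$. If also $v\in\Lambda$, then
$$\mathbb P(|G(v)|>s)\le\Psi_t(s),\qquad0\le a(v)\le\|G(v)\|_{p/2}\le C\lambda_t. \tag{9}$$

## 4. Uniform lower bounds

In this section $(u,\lambda)$ is admissible and $u\in\Lambda_+$. For $x,y\in\Lambda$, set
$$\Delta(x,y)=\varphi(x)+\varphi(y-x)+\varphi(u-y)-\varphi(u).$$
We only consider pairs for which this is finite. Each of $x$, $y$ and $y-x$ is then $\prec_{\Delta(x,y)}u$.

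**Lemma 5.** *Fix integers $t_0$ and $m\in[n/(2K),n]$. Consider the pairs with $t(x)=t_0$ and $m\le t(y-x)\le2m$. Then*
$$\mathbb P\Big(\max_{(x,y)}\Big[-G(x,y)-\frac{\Delta(x,y)}{2K}\Big]>s\Big)\le\Psi_m(s),\qquad s>0.$$
*The same holds with $t(y)=t_0$ in place of $t(x)=t_0$.*

*Proof.* Let $E_s$ be the event that some pair has $-G(x,y)>s$ and $\Delta(x,y)\le4Ks$. The event in the lemma lies in $\bigcup_{j\ge0}E_{2^js}$, so it suffices to show $\mathbb P(E_s)\le\Psi_m(s)$. This is trivial for $s<\sigma_m$. For $s>n^{0.9}$ it follows from (6), since $-G\le\Gamma_n$.

So assume $\sigma_m\le s\le n^{0.9}$, and put $s'=s/10$. All increments below have time at least $m$ and $\varphi=O(n^{0.9})$, so they are central.

*Extending a pair.* Fix a pair with $\Delta(x,y)\le4Ks$, and put $v=y-x$. Choose $\alpha,\alpha'\in[1,4]$ so that $x-\alpha v$ and $y+\alpha'v$ have times $t_0-4m$ and $t_0+4m$. For $z,z'\in W(v,s')$, set
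$$x'=x-\alpha v-z,\qquad y'=y+\alpha'v+z',\qquad v'=[y']-[x'].$$
Subadditivity and (W4), with a supporting form at $v$, give
$$G([x'],[y'])\le G([x'],x)+G(x,y)+G(y,[y'])+2s'+O(1). \tag{10}$$

The vectors $x-[x']$ and $[y']-y$ are $\prec_s8v$, hence $\prec_{33Ks}8u$. By Lemma 4, each of $G([x'],x)$ and $G(y,[y'])$ exceeds $s'$ with probability at most $\Psi_m(s)$. We may assume this is at most $1/4$, since otherwise there is nothing to prove.

Next,
$$20v-v'=(\alpha v-z)+(\alpha'v-z')+(19-2\alpha-2\alpha')v+O(1).$$
Hence $v'\prec_s20v$, and so $v'\prec_{81Ks}20u$. By (7), $W(v,s')$ contains a ball of radius $n^{1/4}$. Thus (W1) and (W2) give
$$M(v',s/2)\le C\operatorname{vol}W(v,s'). \tag{11}$$

*Counting extensions.* Let $\Omega\subset\mathbb R^d\times\mathbb R^d$ be the deterministic set of all $(x',y')$ obtained in this way, from all pairs with $\Delta(x,y)\le4Ks$. By (W2), each of $x',y'$ lies in a fixed translate of $K^C(1+s/\lambda)W(u,\lambda)$. Define
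$$\mathcal I=\int_\Omega\frac{\mathbf 1\{G([x'],[y'])<-s/2\}}{M(v',s/2)^2}\,dx'\,dy'.$$
By $\mathcal H(A)$ and Lemma 4,
$$\mathbb E\mathcal I\le\operatorname{vol}(\Omega)\,M(u,\lambda)^{-2}\,\Psi_m(s)\le\Psi_m(s).$$

On $E_s$, select a witnessing pair of least duration, breaking ties by a fixed rule. Since the time of one endpoint is fixed, the event that $(x,y)$ is selected depends only on the layers in $(t(x),t(y)]$. It is therefore independent of $G([x'],x)$ and $G(y,[y'])$.

Given this event, (10) shows that for each $z,z'\in W(v,s')$ the indicator in $\mathcal I$ equals $1$ with probability at least $1/2$. Integrating over $z,z'$ and using (11), we get $\mathbb E\mathcal I\ge c\,\mathbb P(E_s)$. ∎

Fix a *grid* of at most $K$ integer times in $[0,n]$. A pair is *regular* if its duration is at least $n/K$ and one of its endpoints is at a grid time. A skeleton is regular if all its pieces are. Its *defect* is
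$$\Delta=\sum_i\varphi(x_i-x_{i-1})-\varphi(u).$$
The defect is at least each $\Delta(x_{i-1},x_i)$. Moreover, the sum of any subfamily of the increments is $\prec_\Delta u$.

Given $\omega$, let $S$ be a path sampled from the polymer measure from $0$ to $u$. From now on $\mathbb P$ and $\mathbb E$ include this randomness.

**Lemma 6.** *There is a random variable $\Xi=\Xi(\omega,S)\ge1$ with $\|\Xi\|_{p/2}\le C$ such that:*

*(a) every regular pair satisfies $-G(x,y)\le\Xi\lambda_{t(y-x)}+\Delta(x,y)/(2K)$;*

*(b) every regular skeleton on $S$ satisfies $\sum_iT(x_{i-1},x_i)\le T(0,u)+\Xi\lambda/K$;*

*(c) every regular skeleton on $S$ with $k$ pieces has defect at most $\Xi\lambda\sqrt k$.*

*Proof.* The regular pairs are covered by $K^C$ families as in Lemma 5. This gives (a).

Given $\omega$, the path passes through a given skeleton with probability $\exp(T(0,u)-\sum T(x_{i-1},x_i))$. There are $n^{O(1)}$ regular skeletons. So the largest value of $\sum T(x_{i-1},x_i)-T(0,u)$ over regular skeletons on $S$ has $L^p$ norm $O(\log n)$. This gives (b).

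Summing (a) over the $k\le K$ pieces of a skeleton gives
$$\sum_iT(x_{i-1},x_i)-\varphi(u)\ge\Delta/2-\Xi\lambda\sqrt k.$$
Together with (b) and $\|G(u)\|_{p/2}\le C\lambda$, this gives (c) after enlarging $\Xi$. ∎

## 5. The variance gain

**Lemma 7.** *If $(u_0,\lambda)$ is admissible, there is $\alpha\in[1,1+1/H]$ such that $\operatorname{Var}T(0,[\alpha u_0])\le C\lambda^2/H$.*

*Proof.* **Choice of $\alpha$.** Put $a_\alpha=a([\alpha u_0])$. By (9) and subadditivity, $0\le a_\alpha\le C\lambda$ on $[1,3]$, and $a_{\alpha+\epsilon}\le a_\alpha+C\lambda\sqrt\epsilon$ for $\alpha\le2$ and $1/K\le\epsilon\le1$. Hence
$$(a_\alpha-a_{\alpha+\epsilon})_+\le a_\alpha-a_{\alpha+\epsilon}+C\lambda\sqrt\epsilon.$$
The average of the right side over $\alpha\in[1,1+1/H]$ is at most $C\lambda(H\epsilon+\sqrt\epsilon)$.

Take $\epsilon_j=4H^{-j-6}$ for $j\in\{0,9,\dots,9(h-1)\}$. Since $h\le H$, there is $\alpha$ such that $u=[\alpha u_0]$ and $u^j=[(\alpha+\epsilon_j)u_0]$ satisfy
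$$a(u)-a(u^j)\le C\lambda H^{-j/2-2}\quad\text{for all these }j. \tag{12}$$
Here $u^j=(1+2b_j)u+O(1)$, with $H^{-j-6}\le b_j\le2H^{-j-6}$. After multiplying $\lambda$ by a constant, $(u,\lambda)$ is admissible. Put $n=t(u)$ and $F=-T(0,u)$.

**The recursion.** For $0\le j\le9h$, let $\mathcal J_j$ be the partition of $(0,n]$ into $H^j$ slabs with endpoints $\lfloor in/H^j\rfloor$. These partitions are nested, and $H^{9h}\le\sqrt K$. Apply Lemma 6 with the endpoints of $\mathcal J_{9h}$ as grid.

For a slab $J$, write $\lambda_J=\lambda_{|J|}$, and let $\mathcal O_J$ be generated by the layers outside $J$. Set
$$\mathsf e_j=\sum_{J\in\mathcal J_j}\|F-\mathbb E[F\mid\mathcal O_J]\|_2^2,$$
so that $\mathsf e_0=\operatorname{Var}F$. For $I\in\mathcal J_{j+9}$ contained in $J\in\mathcal J_j$, put
$$\mathbb E_I=\mathbb E[\,\cdot\mid\mathcal O_J,\omega|_I],\qquad\Pi_I=\mathbb E_I-\mathbb E[\,\cdot\mid\mathcal O_J].$$
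For fixed $J$, the $\Pi_I$ are mutually orthogonal projections.

Let $F=\sum_QF_Q$ be the Hoeffding decomposition [7], indexed by sets $Q$ of layers. The sum $\mathsf e_j$ counts $\|F_Q\|_2^2$ once for each slab of $\mathcal J_j$ that meets $Q$. If $Q$ meets $J$, then either it meets two slabs $I\subset J$, or $\|F_Q\|_2^2$ is counted in some $\|\Pi_IF\|_2^2$ with $I\subset J$. Therefore
$$2\mathsf e_j\le\mathsf e_{j+9}+\sum_{I\in\mathcal J_{j+9}}\|\Pi_IF\|_2^2 .$$
We will prove that $\mathsf e_{9h}\le C\lambda^2$, and that for $j=0,9,\dots,9(h-1)$,
$$\sum_{I\in\mathcal J_{j+9}}\|\Pi_IF\|_2^2\le C\lambda^2/H. \tag{13}$$
These give $\mathsf e_0\le C\lambda^2(2^{-h}+1/H)$, which proves the lemma.

**Step 1: resampling a slab.** Let $J\in\mathcal J_j$ with $j\le9h$. Denote by primes the quantities obtained after independently resampling the layers of $J$. Let $x,y$ be the points of $S$ at the two ends of $J$. By subadditivity and Lemma 6,
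$$F-F'\le\Xi\lambda/K+G'(x,y)-G(x,y)\le G'(x,y)+C\Xi\lambda_J.$$
On $\{\Xi\le K\}$ the vector $y-x$ is tame, so (9) applies to $G'(x,y)$ conditionally on $(\omega,S)$. On the complement, Hölder's inequality gives
$$\|(F-F')\mathbf 1_{\Xi>K}\|_{p/4}\le C\lambda\,\mathbb P(\Xi>K)^{2/p}\le C\lambda/K.$$
Since $F-F'$ is symmetric, $\|F-F'\|_{p/4}\le C\lambda_J$. It follows that
$$\|F-\mathbb E[F\mid\mathcal O_J]\|_{p/4}\le C\lambda_J,\qquad\|F(\omega)-F(\hat\omega)\|_{p/4}\le C\lambda_J, \tag{14}$$
whenever $\hat\omega$ has the law of $\omega$ and agrees with it outside $J$. In particular $\mathsf e_{9h}\le C\lambda^2$.

**Step 2: strips.** Fix $j$ as in (13). Call the $k=H^{j+8}$ slabs of $\mathcal J_{j+8}$ *windows*. Each window contains $H$ slabs $I$. A window is *inner* if it is neither the first nor the last.

Let $w_0=\sup\{z_1:z\in W(u/k,\lambda/\sqrt k)\}$. By (7), $w_0\ge n^{1/4}$. Choose $z^*$ in this set with $z_1^*\ge w_0/2$, and put
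$$z=[Hz^*],\qquad w=z_1\ge Hw_0/3.$$
For a space-time point $x$, let $\pi(x)=\bar x_1-t(x)\bar u_1/n$. *Strip $i$* is the set $\{iw\le\pi<(i+1)w\}$. For a window $B$, set
$$\mu_{B,i}=\mathbb P(S\text{ visits strip }i\text{ during }B\mid\omega).$$

For an inner window $B$, let $t_B^-$ be the start of the preceding window and $t_B^+$ the end of the next one. Write $S(r)$ for the space-time point of $S$ at time $r$. Let $t_B\in B$ attain
$$R_B=\max_{r\in B}|\pi(S(r))-\pi(S(t_B^-))|.$$

Take the inner windows in one residue class modulo $3$. The times $t_B^-,t_B,t_B^+$, together with $0$ and $n$, define a regular skeleton on $S$ with at most $k$ pieces. By Lemma 6(c), every sum $v$ of some of its increments satisfies $v\prec_{\Xi\lambda\sqrt k}u$. By (W1) and (W2), $|\pi(v)|\le\Xi kw_0$. Summing positive and negative increments separately, and then over the three classes, gives $\sum_BR_B\le6\Xi kw_0$. Hence
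$$\sum_i\mu_{B,i}\le2+2\,\mathbb E[R_B/w\mid\omega],\qquad\sum_{B\text{ inner}}\mathbb E[R_B/w]\le Ck/H. \tag{15}$$

In the same way, the skeleton $0,S(r),u$ shows that $|\pi(S(r))|\le\Xi Kw$ during inner windows. Thus $\mathbb E\mu_{B,i}\le C\min\{1,(K/|i|)^4\}$, and
$$\sum_i(\mathbb E\mu_{B,i})^{1/2}\le CK. \tag{16}$$

**Step 3: translating a slab.** Fix $J=(t_0,t_1]\in\mathcal J_j$. Let $\Theta$ replace $\omega(x)$ by $\omega(x+z)$ in the layers of $J$, and leave the other layers unchanged. We claim that
$$\|F\circ\Theta^q-F\|_2^2\le C\lambda_J^2/H,\qquad0\le q<H. \tag{17}$$

Write $u^j-u=v_1+v_2$, with $v_1,v_2\in\Lambda$ both equal to $b_ju+O(1)$. Define a longer i.i.d. environment $\omega^+$ by

* $\omega^+(x)=\omega(x)$ for $t(x)\le t_0$,
* $\omega^+(x+v_1)=\omega(x)$ for $t(x)\in J$,
* $\omega^+(x+v_1+v_2)=\omega(x)$ for $t(x)>t_1$,

and fill the two gaps with fresh layers. Let $T^+$ be $T(0,u^j)$ computed in $\omega^+$. It does not depend on $q$.

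Keep only the paths through
$$x,\qquad x+v_1+qz,\qquad y+v_1+qz,\qquad y+v_1+v_2,$$
where $t(x)=t_0$ and $t(y)=t_1$. Without the two gap crossings, their weights sum over $x,y$ to $e^{F\circ\Theta^q}$. The gap crossings have increments $v_1+qz$ and $v_2-qz$. Since $b_j\ge H^2/k$, (W1) gives $qHz^*\in W(b_ju,H^2\lambda/\sqrt k)$. So both increments are tame, and
$$\varphi(v_1+qz)+\varphi(v_2-qz)\le2b_j\varphi(u)+H^2\lambda/\sqrt k+O(1).$$

Apply Jensen's inequality to the sum over $x,y$, and average over the fresh layers. This yields
$$U_q:=-F\circ\Theta^q+\tau(v_1+qz)+\tau(v_2-qz)-\mathbb E[T^+\mid\omega]\ \ge0.$$
By (9) and (12),
$$\mathbb EU_q\le a(u)-a(u^j)+C\lambda\sqrt{b_j}+H^2\lambda/\sqrt k+O(1)\le C\lambda_JH^{-2}.$$
Now $F\circ\Theta^q-F=(U_0-\mathbb EU_0)-(U_q-\mathbb EU_q)$, so its $L^1$ norm is at most $C\lambda_JH^{-2}$. By (14), its $L^4$ norm is at most $C\lambda_J$. The inequality $\|X\|_2^2\le\|X\|_1^{2/3}\|X\|_4^{4/3}$ proves (17).

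Put $\bar F_J=H^{-1}\sum_{q=0}^{H-1}F\circ\Theta^q$. By (17) and orthogonality,
$$\sum_{I\subset J}\|\Pi_IF\|_2^2\le C\lambda_J^2/H+2\sum_{I\subset J}\|\Pi_I\bar F_J\|_2^2. \tag{18}$$

**Step 4: the averaged function.** Let $I\subset B\subset J$, with $B$ an inner window. Let $\omega'$ be an independent copy of $\omega$, on which $\Theta$ also acts. Let $\omega^i$ be $\omega$ with the part of strip $i$ lying in $I$ taken from $\omega'$. Put
$$V_i=\big((\mathbb E_IF)(\omega)-(\mathbb E_IF)(\omega^i)\big)_+.$$
For a random sequence $X=(X_i)_{i\in\mathbb Z}$, define
$$\|X\|_*^2=\sum_i\mathbb EX_i^2,\qquad(\mathcal AX)_i=\frac1H\sum_{q=0}^{H-1}X_{i-q}\circ\Theta^q.$$
The operator $\mathcal A$ preserves order and is a contraction for $\|\cdot\|_*$. The map $\Theta$ commutes with $\mathbb E_I$ and moves the weights of strip $i$ to strip $i-1$. So the Efron–Stein inequality [7] over the strips, applied conditionally on $\mathcal O_J$, gives
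$$\|\Pi_I\bar F_J\|_2\le\|\mathcal AV\|_*.$$

Let $d_i=F(\omega)-F(\omega^i)$. Paths avoiding strip $i$ during $B$ keep their weight, so $d_i\le-\log(1-\mu_{B,i})$. For a constant $C_*\ge1$, therefore,
$$d_i\le2C_*\lambda_I\,\mu_{B,i}+d_i',\qquad d_i'=|d_i|\,\mathbf 1\{|d_i|>C_*\lambda_I,\ \mu_{B,i}>1/2\}.$$
By (14),
$$\mathbb E\big[d_i^4;\ |d_i|>C_*\lambda_I\big]\le(C\lambda_I)^4(C/C_*)^{p/4-4}\le\lambda_I^4K^{-4},$$
if $C_*=C_*(d)$ is large. The Cauchy–Schwarz inequality and (16) then give $\|d'\|_*^2\le C\lambda_I^2/K$.

Now average over the layers in $J\setminus I$. Write $\mathbb E_I\mu_{B,i}=\nu_i+\Pi_I\mu_{B,i}$, where $\nu_i=\mathbb E[\mu_{B,i}\mid\mathcal O_J]$. We obtain
$$\|\Pi_I\bar F_J\|_2^2\le C\lambda_I^2\big(\|\mathcal A\nu\|_*^2+\|\Pi_I\mu_B\|_*^2+1/K\big). \tag{19}$$

The $\nu_i$ are $\Theta$-invariant and lie in $[0,1]$. By (15), their sum $\bar\nu$ is at most $2+o$, where $o=2\mathbb E[R_B/w\mid\mathcal O_J]$. Hence
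$$\sum_i(\mathcal A\nu)_i^2\le\bar\nu\min\{1,\bar\nu/H\}\le9/H+3o.$$
By orthogonality and (15),
$$\sum_{I\subset B}\|\Pi_I\mu_B\|_*^2\le\sum_i\mathbb E\mu_{B,i}^2\le2+2\mathbb E[R_B/w].$$

Since $\lambda_I^2\le2\lambda^2/(kH)$, summing (19) over the $H$ slabs of $B$ gives
$$\sum_{I\subset B}\|\Pi_I\bar F_J\|_2^2\le\frac{C\lambda^2}{kH}\big(1+H\,\mathbb E[R_B/w]\big).$$
By (15), the sum over all inner windows is at most $C\lambda^2/H$.

For the two remaining windows use $\|\Pi_I\bar F_J\|_2\le\|\Pi_IF\|_2\le C\lambda_I$, which follows from (14). They contribute at most $C\lambda^2/k$. Summing (18) over $J$ now proves (13). ∎

## 6. Closing the bootstrap

In this section $(u,\lambda)$ is admissible, $u\in\Lambda_+$, and $g$ is a supporting form at $u$. Put
$$\tilde T(x,y)=T(x,y)-g(y-x),\qquad\tilde\tau=\tau-g,\qquad\tilde\varphi=\varphi-g.$$
Then $\tilde\tau\ge\tilde\varphi\ge0$, $\;\tilde T\ge G$, and $\tilde T(0,u)=G(u)$.

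**Lemma 8.** *Let $10\le L\le p^{100}$, and let $(t_0,t_1]\subset(0,n]$ be a slab of length at least $n/L$. Let $\mathcal Q$ be the set of pairs with $t(x)=t_0$, $t(y)=t_1$ and $\Delta(x,y)\le L\lambda$. To each such pair one can assign a deterministic $v^+\in\Lambda_+$ of the form*
$$v^+=y-x+bu+z,\qquad0\le b\le10L^{-2},\quad z\in6L^{-2}W(u,\lambda),$$
*in such a way that*
$$\mathbb E\max_{\mathcal Q}\big(\tilde\tau(v^+)-\tilde T(x,y)\big)_+\le C\lambda/L.$$
*In particular $\mathbb E\max_{\mathcal Q}(-\tilde T(x,y))_+\le C\lambda/L$.*

*Proof.* Write $W=W(u,\lambda)$ and $\kappa=L^{-2}$. By (W2), each of $x,y$ lies in a fixed translate of $LW$. Such a translate can be covered by $(CL/\kappa)^d$ translates of $\kappa W$. This splits $\mathcal Q$ into at most $L^C$ classes. Fix a representative $(x_0,y_0)$ of each class, so that $x-x_0,\ y-y_0\in2\kappa W$ within the class.

The vector $v_0=y_0-x_0+8\kappa u$ satisfies $v_0\prec_{L\lambda}2u$, so it is tame. Lemma 7 gives $v^+=[\alpha v_0]$ with $0\le\alpha-1\le1/H$ and $\operatorname{Var}T(0,v^+)\le C\lambda^2/H$. Put
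$$x^-=[x_0-4\kappa u],\qquad y^+=x^-+v^+.$$

We have $v_0\in[0,2]u+LW$ and $H\ge L^4$. Also $W$ contains a ball of radius $n^{1/4}$, which absorbs the rounding errors. So both $x-x^-$ and $y^+-y$ have the form $bu+z$ with $3\kappa\le b\le5\kappa$ and $z\in3\kappa W\subset W(bu,3\kappa\lambda)$. This gives the stated form of $v^+$. By (W4), both vectors are tame and have $\tilde\varphi\le3\kappa\lambda$.

By subadditivity,
$$\tilde\tau(v^+)-\tilde T(x,y)\le|T(x^-,y^+)-\tau(v^+)|+\tilde T(x^-,x)_++\tilde T(y,y^+)_+.$$
Evaluate this at the maximizing pair. The first term depends only on the class, so its expectation is at most $L^C\lambda/\sqrt H\le\lambda/L$. The maximizing pair depends only on the layers in $(t_0,t_1]$, while the other two terms use layers outside this slab. By (9), each has expectation at most $3\kappa\lambda+C\lambda\sqrt\kappa\le C\lambda/L$. ∎

**Lemma 9.** $\mathbb E|G(u)|\le C\lambda p^{-10}$.

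*Proof.* Let $L=p^{20}$. Lemma 8 for the slab $(0,n]$ gives $\mathbb E(-G(u))_+\le C\lambda/L$. It remains to show that $a(u)\le C\lambda/\sqrt L$.

Let $U=(L-1)u$. The pair $(U,\lambda')$ is admissible for some $\lambda'\le C\sqrt L\,\lambda$, and $g$ supports $\varphi$ at $U$. Divide $(0,t(U)]$ into $L^2$ slabs whose lengths differ by at most one. Sample a polymer path from $0$ to $U$. Let $v_i$ be its increment across slab $i$, and $\tilde T_i$ the value of $\tilde T$ on that piece.

Apply Lemma 6 to $(U,\lambda')$. Also apply Lemma 8 to $(U,\lambda')$, with parameter $L^4$, in each slab. By Markov's inequality there is an outcome on which $\Xi\le C$, $G(U)\le C\lambda'$, and the $L^2$ maxima in Lemma 8 sum to at most $C\lambda'/L^2$. For this outcome,
$$\sum_i\tilde T_i\le C\lambda\sqrt L,\qquad v_i\prec_{CL^{3/2}\lambda}U,$$
$$\tilde\varphi(v_i)\le\tilde T_i+C\lambda L^{-1/2},\qquad\tilde\tau(v_i^+)\le\tilde T_i+C\lambda L^{-3/2}.$$
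Fix it, so that all these quantities are now deterministic.

Apply Carathéodory's theorem to the average of the points $(v_i,\tilde T_i)\in\mathbb R^{d+2}$. It gives weights $\gamma_i\ge0$, at most $d+3$ of them nonzero, with
$$\sum\gamma_i=L,\qquad\sum\gamma_iv_i=(1-1/L)u,\qquad\sum\gamma_i\tilde T_i\le C\lambda/\sqrt L.$$
Writing $\{\gamma\}$ for the fractional part, set
$$r=u-\sum\lfloor\gamma_i\rfloor v_i^+=\sum\{\gamma_i\}v_i+r',\qquad r'=u/L-\sum\lfloor\gamma_i\rfloor(v_i^+-v_i).$$

Since $W(U,\lambda')\subset LW(u,\lambda)$, we have $r'=bu+z$ with $1/(2L)\le b\le1/L$ and $z\in6L^{-6}W(u,\lambda)\subset W(bu,\lambda/L)$. By (W4), $\tilde\varphi(r')\le\lambda/L$.

The vector $r$ lies in $\Lambda_+$ and has time between $n/(2L)$ and $Cn/L$. It is tame by (W3) and (W4). So $a(r)\le C\lambda/\sqrt L$ by (9). Finally,
$$a(u)=\tilde\tau(u)\le\sum\lfloor\gamma_i\rfloor\tilde\tau(v_i^+)+\sum\{\gamma_i\}\tilde\varphi(v_i)+\tilde\varphi(r')+a(r)\le\sum\gamma_i\tilde T_i+\frac{C\lambda}{\sqrt L}\le\frac{C\lambda}{\sqrt L}.\qquad∎$$

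**Proof of Proposition 3.** Let $u\in\Lambda_+$ be central with time $n$, and write $\rho=\rho(u,\lambda)$. We must show that $\mathbb P(|G(u)|>\lambda)\le\rho/2$.

This is trivial if $\rho>2$. If $n$ is bounded, or if $\varphi(u)+\lambda\ge n^{0.9}$, it follows from (8) once $A\ge A_0$. In the latter case we use $(\varphi(u)+\lambda)^{100D}n^{-80D}\ge n^{10D}$. So we may assume that $(u,\lambda)$ is admissible. Recall that $\rho=(\sigma/\lambda)^p$, and put $L=p^3$.

*A truncation bound.* Suppose $Y_1,\dots,Y_L\ge0$ are independent and satisfy
$$\mathbb P(Y_i>s)\le\Psi_{n/L}(s),\qquad\mathbb EY_i\le C\lambda p^{-10}. \tag{20}$$
We claim that
$$\mathbb P\Big(\sum Y_i>\lambda/2\Big)\le\rho/6. \tag{21}$$
First, $\mathbb P(\max Y_i>\lambda/(4p))\le L(C/\sqrt p)^p\rho$. Next, the tail bound gives $\mathbb EY_i\le C\sigma$. Taking the geometric mean of the two bounds on $\mathbb EY_i$ gives $\sum\mathbb EY_i\le Cp^{-2}\sqrt{\sigma\lambda}$. Chernoff's bound now gives
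$$\mathbb P\Big(\sum\min\{Y_i,\lambda/(4p)\}\ge\lambda/2\Big)\le\Big(\frac{2e\sum\mathbb EY_i}\lambda\Big)^{2p}\le(C/p^2)^{2p}\rho.$$
For large $h$, these two estimates prove (21).

*Upper deviations.* Put $x_i=[iu/L]$ and $Y_i=G(x_{i-1},x_i)_+$. Then $G(u)\le\sum Y_i+O(1)$. The increments are tame, so (20) holds by (9) and by Lemma 9 applied to each increment. Thus $\mathbb P(G(u)>\lambda)\le\rho/6$.

*Lower deviations.* Use the same $L$ slabs. Taking maxima over pairs whose endpoints are at the two ends of slab $i$, define
$$Y_i'=\max\Big(-G(x,y)-\frac{\Delta(x,y)}{2K}\Big)_+,\qquad Y_i''=\max_{\Delta(x,y)\le2L\lambda}(-\tilde T(x,y))_+,\qquad Y_i=Y_i'\wedge Y_i''.$$
The $Y_i$ are independent. They satisfy (20), by Lemma 5 and by Lemma 8 with parameter $p^{10}$.

Suppose $G(u)<-\lambda$. There are $n^{O(1)}$ skeletons at the slab endpoints, so one of them satisfies
$$\sum\tilde T=\Delta+\sum G<-3\lambda/4,$$
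where the sums run over its pieces and $\Delta$ is its defect. There are two cases.

* If $\Delta>2L\lambda$, then $\sum Y_i'\ge\Delta/2$, so some $Y_i'$ exceeds $\lambda$. By Lemma 5 this has probability at most $L(C/\sqrt L)^p\rho\le\rho/6$.
* If $\Delta\le2L\lambda$, then piece $i$ satisfies $-\tilde T\le Y_i+L\lambda/K$, so $\sum Y_i>\lambda/2$. By (21) this has probability at most $\rho/6$.

The three probabilities sum to at most $\rho/2$, which proves $\mathcal H(A/2)$. No threshold in the proof depended on $A$ or $N$. ∎

## 7. Proof of the Theorem

Let $N\to\infty$ in Proposition 3, and use $M(u,\lambda)\le Ct^d$. Put $\varepsilon=D/p$, which depends only on $d$. For $v\in\Lambda_+$ with time $t$ and $\varphi(v)\le t^{0.6}$, we obtain
$$\mathbb P\big(|G(v)|>t^{1/2-\varepsilon}\big)=O\big(t^{D+60D-80D+2d}\big)=O(t^{-17D}). \tag{22}$$
We prove the theorem with $\chi=1/(2+\varepsilon)$.

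**Normalization.** Set $P_n=\log\sum_{t(y)=n}e^{-T(0,y)}$.

In the point-to-line case take $\ell=ft$ and $\xi=0$, so that $X_n=P_n$. By symmetry and convexity, $\tau(y)\ge n\varphi(1,0)$ when $t(y)=n$. Hence $P_n\le-n\varphi(1,0)+\Gamma_n+O(\log2n)$. Since $\mathbb EP_n=o(n)$, this gives $\varphi(1,0)=0$.

In the point-to-point case, subtract from $\ell=ft$ a supporting form of $\varphi$ at $(1,\xi)$. This preserves $\tau\ge0$ and makes $\varphi(1,\xi)=0$. By Lemma 2, $f(\xi)=\ell(1,\xi)$.

In both cases put $u_n=(n,y_n)$. Then $\varphi(u_n)=O(1)$ and $-T(0,u_n)\le P_n$. Moreover $X_n$ equals one of these last two variables, up to $O(1)$. So (3) follows once we show that, for small $\theta>0$,
$$\log\mathbb Ee^{\theta T(0,u_n)}\le O(1+n\theta^{2+\varepsilon}),\qquad\log\mathbb Ee^{\theta P_n}\le O(1+n\theta^{2+\varepsilon}). \tag{23}$$
Let $m=\lfloor\theta^{-2}\rfloor$.

**The first bound in (23).** If $v\in\Lambda_+$ has $\varphi(v)=O(1)$, then (22) and Lemma 2 give $\tau(v)=O(t(v)^{1/2-\varepsilon})$. By (5), $\mathbb Ee^{2\theta T(0,v)}=O(1)$ when $t(v)\le2m$. This handles $n<m$.

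When $m\le t(v)\le2m$, (22) and the Cauchy–Schwarz inequality give
$$\mathbb Ee^{\theta T(0,v)}\le e^{O(m^{-\varepsilon})}.$$
For $n\ge m$, split $u_n$ at points $u_r$ into at most $n/m$ such increments. Subadditivity and independence give
$$\log\mathbb Ee^{\theta T(0,u_n)}\le O(nm^{-1-\varepsilon})=O(n\theta^{2+2\varepsilon}).$$

**The second bound in (23).** The sequence $\mathbb EP_n$ is superadditive, by Jensen's inequality. It is at most $\mathbb E\Gamma_n+O(\log2n)=o(n)$, so $\mathbb EP_n\le0$. By (5), $\mathbb Ee^{\theta P_r}=O(1)$ for $r<m$.

Let $n\le n_1:=\lfloor m^{1+\varepsilon}\rfloor$. Split $(0,n]$ into an initial slab of length $r<m$ and at most $m^\varepsilon$ slabs of length $m$. Then
$$P_n\le P_r+\sum_i\big(Y_i+O(\log m)\big),$$
where $Y_i$ is the maximum of $(-T(x,y))_+$ over the $O(m^{3d})$ reachable pairs crossing slab $i$.

Each such pair satisfies
$$\mathbb P\big(-T(x,y)>m^{1/2-\varepsilon}\big)=O(m^{-17D}).$$
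This follows from (22) if $\varphi(y-x)\le m^{0.6}$, and from (5) otherwise. Also $\mathbb Ee^{-2\theta T(x,y)}=O(1)$, because $\tau\ge0$. By Cauchy–Schwarz,
$$\mathbb Ee^{\theta Y_i}\le e^{m^{-\varepsilon}}+O(m^{3d-8D})=e^{O(m^{-\varepsilon})}.$$
By independence, $\mathbb Ee^{\theta P_n}=O(1)$ for all $n\le n_1$.

For larger $n$ we use the subadditivity of $s\mapsto s^\theta$, as in [9, Section 7]:
$$\mathbb Ee^{\theta P_{n_1+n}}\le(2n_1+1)^d\,\mathbb Ee^{\theta P_{n_1}}\,\mathbb Ee^{\theta P_n}.$$
Hence for all $n$,
$$\log\mathbb Ee^{\theta P_n}\le O\big(1+(n/n_1)\log m\big)=O(1+n\theta^{2+\varepsilon}).$$
This proves (23), and so (3).

**Consequences.** Apply Markov's inequality to (3), with $|\theta|$ a small multiple of $x^{\chi/(1-\chi)}$. This gives (4) with some constant prefactor, which can be replaced by $2$ after decreasing $c_1$.

Taking $\theta=\pm c_1n^{-\chi}$ in (3) gives $\|X_n\|_q=O(n^\chi)$ for every $q$, and with it the bounds on the variance and the mean. Since $|\theta|n^\chi\le1+n|\theta|^{1/\chi}$, the bounds (3) and (4) also hold for $X_n-\mathbb EX_n$. The almost sure rate follows from (4) and the Borel–Cantelli lemma. ∎

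## References

1. K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, *Ann. Probab.* 25 (1997), 30–55.
2. K. S. Alexander and N. Zygouras, Subgaussian concentration and rates of convergence in directed polymers, *Electron. J. Probab.* 18 (2013); arXiv:1204.1819.
3. S. Armstrong and A. Bou-Rabee, Fluctuation bounds for rotationally invariant first-passage percolation, arXiv:2610.42124 (2026).
4. R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: Breaking the $n/\log n$ variance barrier, arXiv:2604.01214 (2026).
5. I. Benjamini, G. Kalai and O. Schramm, First passage percolation has sublinear distance variance, *Ann. Probab.* 31 (2003), 1970–1978.
6. D. Burago, Periodic metrics, *Adv. Soviet Math.* 9 (1992), 205–210.
7. B. Efron and C. Stein, The jackknife estimate of variance, *Ann. Statist.* 9 (1981), 586–596.
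8. C. R. Hobby and J. R. Rice, A moment problem in $L_1$ approximation, *Proc. Amer. Math. Soc.* 16 (1965), 665–670.
9. Q. Liu and F. Watbled, Exponential inequalities for martingales and asymptotic properties of the free energy of directed polymers in random environment, arXiv:0812.1719 (2008).
10. T. Seppäläinen, Scaling for a one-dimensional directed polymer with boundary conditions, *Ann. Probab.* 40 (2012), 19–73.
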